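\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\isoto}{\stackrel{\sim}{\longrightarrow}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

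\begin{document}

\title[Local indecomposability]{Local indecomposability for Hilbert and Picard modular forms: lifting supersingular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a non-CM Hilbert newform of parallel weight two, and let $v$ be an ordinary place above an odd prime $p$ dividing neither the level nor the discriminant. We prove that for at least one prime $\lambda|p$ of the coefficient field, the $\lambda$-adic representation of $f$ is indecomposable at $v$. This answers Greenberg's question at $v$ whenever there is only one such $\lambda$, and in particular for forms with rational coefficients. We do not assume that $f$ comes from an abelian variety. The result is a special case of a theorem on conjugate self-dual representations of $\GL_3$, which is proved by lifting divisors on Picard modular surfaces from characteristic $p$.
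\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{}
Let $f$ be an elliptic newform of weight at least $2$, and let $\lambda|p$ be a prime of its coefficient field at which $f$ is ordinary. Then $\rho_{f,\lambda}|_{G_{\Q_p}}$ is an extension of one character by another, and the extension splits if $f$ has complex multiplication. Greenberg asked whether this is the only way in which it can split (see \cite{GV}). For forms attached to elliptic curves the answer is yes: a splitting makes the curve isogenous to the canonical lift of its reduction, so that a multiple of the Frobenius endomorphism lifts to characteristic zero (see the appendix to Chapter IV of \cite{Se}).

The same question can be asked over a totally real field $F$. Ordinary forms are abundant in this setting. Barnet-Lamb, Gee and Geraghty \cite{BLGG} show that, under mild hypotheses, a modular mod $p$ representation which is reducible above $p$ has an ordinary modular lift of parallel weight two. One would like to know whether the local extension classes of such forms can vanish.

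The known results are of two kinds. Ghate and Vatsal \cite{GV}, and then Balasubramanyam, Ghate and Vatsal \cite{BGV}, treat the generic member of a Hida family, under hypotheses on the residual representation. Such results do not decide the question for a given form. The results on individual forms go through abelian varieties. Emerton \cite{Em} explained that splitting at every $\lambda|p$ should force complex multiplication, by a $p$-adic variational Hodge conjecture which is available for abelian varieties. Hida \cite{Hi} and Zhao \cite{Zh} treat a single $\lambda$ for abelian varieties with real multiplication. Zhao's theorem applies to a form of parallel weight two provided that $[F:\Q]$ is odd or the form is square integrable at some finite place. For the remaining forms, for instance those of level one over a field of even degree, no abelian variety is known in general (see \cite{BR93} and \cite{Bl}).

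In this paper we give an argument which needs no abelian variety attached to the form. Suppose that $f$ is non-CM of parallel weight two, that $p$ is odd and prime to the level and to the discriminant of $F$, and that $f$ is ordinary at $v|p$. We show that $\rho_{f,\lambda}|_{G_{F_v}}$ is indecomposable for some $\lambda|p$ (Theorem \ref{thm:hilbert}). We also prove the corresponding statement for conjugate self-dual cuspidal representations of $\GL_3$ of weight $0$ over a CM field, at places inert over the totally real subfield (Theorem \ref{thm:main} and Corollary \ref{cor:gl3}). Here abelian varieties are not merely unknown but in general unavailable. If the monodromy group contains $\SL_3$, then its Lie algebra has $\pm2$ among its Hodge--Tate weights, which cannot happen for a representation built from Tate modules.

These results fall short of a full answer to Greenberg's question. We say nothing about higher weights or about the finitely many excluded primes. When the coefficient field has several primes above $p$, we prove indecomposability at one of them, rather than at each.

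The overall strategy is that of Serre and Emerton: a local splitting should allow an algebraic cycle in characteristic $p$ to be lifted. To make it unconditional one needs a cycle of codimension one, so that the $p$-adic Lefschetz theorem of Berthelot and Ogus \cite{BO} applies. As in \cite{Bl}, the adjoint of $\rho_{f,\lambda}$ can be found in the second cohomology of a Picard modular surface $X$. The graph of Frobenius has codimension two in $X\times X$, so it is of no use for this purpose.

However, the adjoint representation has the Frobenius eigenvalue $1$, and so contributes a Tate class to the special fibre of $X$ itself. We are free to choose the CM field defining $X$. If we choose it to be inert at $v$, then a theorem of Xiao and Zhu \cite{XZ} shows that this class comes from supersingular curves. These curves take the place of the Frobenius endomorphism of the missing abelian variety. Local splitting at every $\lambda$ puts their crystalline classes in the first step of the Hodge filtration. They therefore lift, and the lifts give Tate classes over a number field, which a non-CM form cannot have.

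Section \ref{sec:lift} contains the lifting criterion, for an arbitrary variety with good reduction. In section \ref{sec:picard} we recall what we need about Picard modular surfaces and produce the divisors. The theorems are deduced in section \ref{sec:main}.

\subsection{Notation}
We write $G_M$ for the absolute Galois group of a field $M$, and $\epsilon$ for the $p$-adic cyclotomic character. We regard $\Qbar$ as a subfield of $\C$ and fix an embedding $\Qbar\hookrightarrow\Qpbar$. The letter $\iota$ denotes a varying isomorphism $\Qpbar\isoto\C$.

Let $K/\Q_p$ be finite, with residue field of order $p^d$. The \emph{Frobenius eigenvalues} of a crystalline representation $T$ of $G_K$ are the eigenvalues of $\varphi^d$ on $D_{\cris}(T)$. For a smooth projective variety $Y$ over an algebraically closed field, $\NS(Y)$ denotes the N\'eron--Severi group tensored with $\Q$.

Throughout, $L$ is an imaginary CM field with maximal totally real subfield $F$. We use the term RACSDC (regular algebraic, conjugate self-dual, cuspidal) as in \cite{BLGG}. If $\Pi$ is a RACSDC representation of $\GL_3(\A_L)$ of weight $0$, with associated Galois representations $r_{p,\iota}(\Pi)$, we put
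\[
T_\iota=r_{p,\iota}(\Pi)\otimes\epsilon .
\]
Thus $T_\iota^c\cong T_\iota^\vee$. If $w|p$ and $\Pi_w$ is unramified, then $T_\iota|_{G_{L_w}}$ is crystalline, and $\iota$ carries its Frobenius eigenvalues to the Satake parameters of $\Pi_w$ (see \cite{BLGGT}).

We say that $\Pi$ is \emph{non-CM} if every $T_\iota$ is irreducible on every open subgroup of $G_L$. By Theorem 2.2.1 of \cite{BR92}, this fails only for representations induced from a character of a cubic extension of $L$.

\section{Lifting divisors.}\label{sec:lift}

\subsection{}
We use the following result of Berthelot and Ogus (Theorem 3.8 of \cite{BO}), combined with Grothendieck's existence theorem.

\begin{thm}\label{thm:BO}
Let $K/\Q_p$ be finite, let $\cX$ be smooth and projective over $\cO_K$, and let $\mathcal M$ be a line bundle on the special fibre. Suppose that the crystalline Chern class of $\mathcal M$, viewed in $H^2_{\dR}(\cX_K/K)$, lies in $\Fil^1$. Then some positive tensor power of $\mathcal M$ extends to a line bundle on $\cX$.
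\end{thm}

Let $k\subset\Qbar$ be a number field, and let $K$ be its closure in $\Qpbar$. Let $X$ be a smooth projective variety over $k$, not necessarily connected, with a smooth projective model $\cX$ over $\cO_K$. By a \emph{good projector} on $X$ we mean a $\Q$-linear combination $e$ of finite \'etale self-correspondences of $X$ such that
\begin{itemize}
\item each of the correspondences extends to a finite \'etale correspondence on $\cX$, and
\item $e$ acts as an idempotent on $H^2(X(\C),\Q)$.
\end{itemize}

For $\ell\ne p$, both $\NS(X_{\Qbar})$ and $\NS(\cX_{\Fpbar})$ inject into
\[
H^2(X_{\Qbar},\Q_\ell(1))=H^2(\cX_{\Fpbar},\Q_\ell(1)).
\]
Hence $e$ is an idempotent on both groups, and the specialisation map from the first to the second is injective and commutes with $e$.

\begin{prop}\label{prop:lift}
Let $e$ be a good projector on $X$. Suppose that, as a representation of $G_K$,
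\[
eH^2(X_{\Qbar},\Qpbar(1))=U_0\oplus U_1,
\]
where
\begin{enumerate}
\item $G_K$ acts trivially on $U_0$, and
\item no Frobenius eigenvalue of $U_1$ is a root of unity.
\end{enumerate}
Then specialisation gives an isomorphism $e\NS(X_{\Qbar})\isoto e\NS(\cX_{\Fpbar})$.
\end{prop}

\begin{proof}
Only surjectivity has to be proved. Let $\mathcal L$ be a line bundle on $\cX_{\Fpbar}$. Both hypotheses survive a finite extension of $K$, so we may assume that $\mathcal L$ is defined over the residue field of $K$. Choose $N\ge1$ such that $Ne$ has integer coefficients. Finite \'etale correspondences act on line bundles by pullback and norm, so we can form $\mathcal M=(Ne)\mathcal L$.

Put $U=eH^2(X_{\Qbar},\Q_p(1))$. The crystalline comparison isomorphism \cite{Fa} commutes with pullback and trace, and hence with $e$. It therefore identifies the crystalline Chern class of $\mathcal M$ with an element
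\[
\xi\in D_{\cris}(U)^{\varphi=1}.
\]
It also identifies $\Fil^0D_{\dR}(U)$ with $e\Fil^1H^2_{\dR}(X_K/K)$.

After extending coefficients to $\Qpbar$ we have a decomposition of filtered $\varphi$-modules
\[
D_{\cris}(U)\otimes_{\Q_p}\Qpbar=D_{\cris}(U_0)\oplus D_{\cris}(U_1).
\]
By (2), the component of $\xi$ in the second summand is zero. By (1), $D_{\dR}(U_0)=\Fil^0D_{\dR}(U_0)$. It follows that $\xi\in\Fil^0D_{\dR}(U)$.

By Theorem \ref{thm:BO}, a positive power of $\mathcal M$ extends to $\cX$. Thus $e[\mathcal L]$ is the specialisation of a class $y\in\NS(X_{\Qpbar})$. The N\'eron--Severi group does not change under an extension of algebraically closed fields, so $y\in\NS(X_{\Qbar})$. Finally, $ey$ also specialises to $e[\mathcal L]$.
\end{proof}

Theorem \ref{thm:BO} concerns actual line bundles, so it is essential that $e$ has rational coefficients. This is why all the primes $\lambda|p$ enter our theorems at once.

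\section{Picard modular surfaces.}\label{sec:picard}

\subsection{The setting}\label{subsec:setting}
We make the following assumptions.
\begin{itemize}
\item $\Pi$ is a non-CM RACSDC representation of $\GL_3(\A_L)$ of weight $0$.
\item $p$ is odd and unramified in $L$, and $\Pi$ is unramified at all places above $p$.
\item $v|p$ is a place of $F$ which is inert in $L$, and $w$ is the place above it.
\end{itemize}

\begin{lem}\label{lem:satake}
The Satake parameters of $\Pi_w$ are $z,1,z^{-1}$ for some $z\in\C^\times$.
\end{lem}

\begin{proof}
As $\Pi_w$ is unramified we have $\Pi_w\cong\Pi_w^c\cong\Pi_w^\vee$. The parameters are therefore of the form $z,\eta,z^{-1}$ with $\eta=\pm1$. Here $\eta$ is the value of the central character $\omega$ of $\Pi$ on a uniformiser, which we may take to lie in $F_v$.

The restriction of $\omega$ to $\A_F^\times$ is trivial on norms from $L$, so it is either trivial or the quadratic character of $L/F$. It is trivial at the infinite places because $\Pi$ has weight $0$. Hence it is trivial, and $\eta=1$.
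\end{proof}

For the rest of this section we assume also that $F\ne\Q$. Embed $L$ in $\Qbar$ so that $\Qbar\hookrightarrow\Qpbar$ induces $w$. Choose $a\in F^\times$ which is a unit above $p$, negative under the resulting real embedding of $F$, and positive under all the others. Let $V$ and $V'$ be the hermitian spaces over $L$ with Gram matrices $\mathrm{diag}(1,1,a)$ and $\mathrm{diag}(1,1,1)$, and put
\[
G=\Res_{F/\Q}U(V),\qquad G'=\Res_{F/\Q}U(V').
\]
Since the rank is odd, $V$ and $V'$ are similar at every finite place. We may thus identify $G(\A^\infty)$ with $G'(\A^\infty)$, in such a way that the standard hyperspecial subgroups at $p$ correspond. The Shimura varieties $\Sh_{\mathcal K}(G)$ are projective surfaces with reflex field $L$.

We need the following consequences of the work of Rogawski. For the first, see Chapters 13 and 14 of \cite{Ro}. The second is the case $N=3$ of Hypothesis 3.2.10 of \cite{LTXZZ}, which holds by Proposition 3.2.11 of that paper. (It requires $r_{p,\iota}(\Pi)$ to be irreducible, which we have assumed.)

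\begin{thm}\label{thm:rog}
\begin{enumerate}
\item There is an automorphic representation $\sigma$ of $G'(\A)$ with base change $\Pi$, which is trivial at infinity and unramified at $p$.
\item Let $\sigma_1$ be any automorphic representation of $G(\A)$ with base change $\Pi$. Then the multiplicity space of $\iota^{-1}\sigma_1^\infty$ in $\varinjlim_{\mathcal K} H^2(\Sh_{\mathcal K}(G)_{\Qbar},\Qpbar)$ is isomorphic to $r_{p,\iota}(\Pi)^c$ as a representation of $G_L$.
\end{enumerate}
\end{thm}

Fix $\sigma$ as in (1), and a neat level $\mathcal K$, hyperspecial at $p$, with $(\sigma^\infty)^{\mathcal K}\neq0$. Let $\mathbb T$ be the spherical Hecke algebra of $G$ with rational coefficients, away from $p$ and from a sufficiently large finite set of primes. Let $\theta:\mathbb T\to\C$ be the character by which it acts on $(\sigma^\infty)^{\mathcal K}$.

\subsection{Supersingular curves}
The Shimura datum of $G$ is not of Hodge type, so we modify it as in section 3 of \cite{RSZ}. Let
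\[
Z=\{x\in\Res_{L/\Q}\mathbb G_m: x\bar x\in\mathbb G_m\}.
\]
A CM type containing our embedding of $L$ defines a Shimura datum for the torus $Z$. The product datum for $\widetilde G=Z\times G$ is of PEL type, and the centre of $\widetilde G$ is a torus.

Choose a neat level $\mathcal K_Z$ for $Z$ which is maximal at $p$, and put
\[
X=\Sh_{\mathcal K_Z\times\mathcal K}(\widetilde G).
\]
We regard $X$ as a variety over a number field $k\supset L$, chosen large enough that $X$ is a disjoint union of copies of $\Sh_{\mathcal K}(G)_k$. As before, $K$ is the closure of $k$ in $\Qpbar$. The integral canonical model gives a smooth model $\cX$ over $\cO_K$, on which the prime-to-$p$ Hecke correspondences are finite \'etale \cite{Ki}. This model is projective because $G$ is anisotropic \cite{MP}.

The next statement is a special case of parts (1) and (2) of Theorem 1.1.4 of \cite{XZ}. Fix a prime $\ell\ne p$ and identify $\Qbar_\ell$ with $\C$.

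\begin{thm}[Xiao--Zhu]\label{thm:XZ}
The basic locus of $\cX_{\Fpbar}$ is a union of projective curves. The $\Qbar_\ell$-vector space $B$ with basis its irreducible components is Hecke equivariantly isomorphic to the space of functions on
\[
(Z\times G')(\Q)\backslash(Z\times G')(\A^\infty)/(\mathcal K_Z\times\mathcal K).
\]
If $z$ is not a root of unity, then the cycle class map $B\to H^2(\cX_{\Fpbar},\Qbar_\ell(1))$ is injective on the $(1\otimes\sigma^\infty)$-isotypic part of $B$.
\end{thm}

Let us indicate why the hypotheses of \emph{loc.\ cit.} hold. Apart from the conditions on the datum, the centre and the prime which have already been checked, there are two.

The first is that the subspace $V_{\mu^*}^{\mathrm{Tate}_p}$ of the minuscule representation attached to the datum is non-zero. This is the sum of the weight spaces for those weights whose sum over a Frobenius orbit is central. Up to sign and a central shift, the weights here are the standard weights $e_1,e_2,e_3$ of a single factor $\GL_3$ lying over $v$. As $v$ is inert, the first power of Frobenius which preserves this factor sends $e_i$ to $-e_{4-i}$. The subspace is therefore the line of weight $e_2$.

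The second is that the Satake parameter is general with respect to the minuscule representation, in the sense of Definition 1.4.2 of \cite{XZ}. This condition involves only the relative roots of the factor at $v$. It can fail only if one of them takes a value on the parameter which is a root of unity, and so only if $z$ is a root of unity.

\begin{prop}\label{prop:projector}
Suppose that $z$ is not a root of unity. Then there is a good projector $e$ on $X$ such that
\begin{enumerate}
\item $eH^2(X_{\Qbar},\Qpbar(1))$ is a direct sum of representations of $G_k$ of the form $T_\iota^\vee|_{G_k}$, for various $\iota$, and
\item $e\NS(\cX_{\Fpbar})\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorems \ref{thm:rog}(1) and \ref{thm:XZ}, there is a $\Qbar_\ell$-linear combination $b$ of curves on $\cX_{\Fpbar}$ whose cohomology class is a non-zero $\theta$-eigenvector. In particular, $\theta$ occurs in $H^2(X(\C),\C)$.

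By Matsushima's formula, $\mathbb T$ acts on $H^2(X(\C),\Q)$ through a product of number fields. Choose $e\in\mathbb T$ lifting the idempotent of the factor through which $\theta$ factors. This is a good projector. It fixes the class of $b$, so $e[C]\neq0$ for at least one of the curves $C$ occurring in $b$. This proves (2).

The $\Qpbar$-valued characters of the chosen factor are the $\iota^{-1}\circ\theta$. Hence $eH^2(X_{\Qbar},\Qpbar(1))$ is the direct sum of the corresponding eigenspaces. By strong multiplicity one, every automorphic representation of $G(\A)$ with Hecke eigenvalues $\theta$ has base change $\Pi$. Theorem \ref{thm:rog}(2) then shows that the $(\iota^{-1}\circ\theta)$-eigenspace is a direct sum of copies of $T_\iota^c\cong T_\iota^\vee$. This proves (1).
\end{proof}

\section{Main Results.}\label{sec:main}

\subsection{}
We first show that a local invariant vector always splits off.

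\begin{lem}\label{lem:split}
Make the three assumptions listed at the start of section \ref{subsec:setting}, and suppose that $z$ is not a root of unity. Fix $\iota$.
\begin{enumerate}
\item $T_\iota$ has a non-zero $G_{L_w}$-invariant vector if and only if $T_\iota^\vee$ does.
\item If some open subgroup of $G_{L_w}$ fixes a non-zero vector of $T_\iota$, then $T_\iota|_{G_{L_w}}$ is the direct sum of the trivial character and a representation with Frobenius eigenvalues $\iota^{-1}(z)^{\pm1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $v$ is inert, we can define $T_\iota^c$ using an element of $G_{F_v}\smallsetminus G_{L_w}$. Such an element normalises $G_{L_w}$. Hence $T_\iota$ and $T_\iota^c\cong T_\iota^\vee$ have spaces of $G_{L_w}$-invariants of the same dimension, which gives (1).

For (2), let $T_0\neq0$ be the space of vectors with open stabiliser in $G_{L_w}$. It is a crystalline subrepresentation with finite image. It is therefore unramified, and its Frobenius eigenvalues are roots of unity. By Lemma \ref{lem:satake}, it is a line with trivial action.

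By (1), there is also a $G_{L_w}$-equivariant surjection $T_\iota\to\Qpbar$. If this vanished on $T_0$, the trivial character would occur twice among the Jordan--H\"older factors of $T_\iota|_{G_{L_w}}$, and $1$ would be a repeated Frobenius eigenvalue. So the kernel of the surjection is a complement to $T_0$.
\end{proof}

\begin{thm}\label{thm:main}
Let $L$ be an imaginary CM field with maximal totally real subfield $F$, and let $\Pi$ be a non-CM RACSDC representation of $\GL_3(\A_L)$ of weight $0$. Assume that
\begin{enumerate}
\item $p$ is odd and unramified in $L$, and $\Pi$ is unramified above $p$;
\item $w|p$ is a place of $L$ which is inert over $F$;
\item the Satake parameters of $\Pi_w$ are not all roots of unity.
\end{enumerate}
Then there is an isomorphism $\iota:\Qpbar\isoto\C$ such that no open subgroup of $G_{L_w}$ fixes a non-zero vector of $r_{p,\iota}(\Pi)\otimes\epsilon$.
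\end{thm}

\begin{proof}
If $F=\Q$, we replace $L$ by its compositum with a real quadratic field in which $p$ splits, and $\Pi$ by its base change. The base change is cuspidal because $3$ is odd \cite{AC}. The hypotheses are preserved and the local representations at $w$ do not change. We may therefore assume that $F\ne\Q$, and take $X$ and $e$ as in Proposition \ref{prop:projector}.

Suppose that the conclusion fails for every $\iota$. By Lemma \ref{lem:split}(2), each $T_\iota^\vee|_{G_{L_w}}$ is the sum of the trivial character and a representation none of whose Frobenius eigenvalues is a root of unity. As $K\supset L_w$, part (1) of Proposition \ref{prop:projector} shows that the hypotheses of Proposition \ref{prop:lift} hold. Using part (2), we obtain
\[
e\NS(X_{\Qbar})\cong e\NS(\cX_{\Fpbar})\neq0 .
\]

A non-zero element of $e\NS(X_{\Qbar})$ is represented by a $\Q$-divisor defined over a number field. Its class in $eH^2(X_{\Qbar},\Qpbar(1))$ is non-zero, and is fixed by an open subgroup of $G_k$. Hence some $T_\iota^\vee$ is reducible on an open subgroup of $G_L$. This contradicts the assumption that $\Pi$ is non-CM.
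\end{proof}

We now specialise to the ordinary case. Let $E\subset\C$ be the number field generated by the sums of the Satake parameters of $\Pi$ at its unramified places. As $\Pi$ is unitary and conjugate self-dual, $E$ is stable under complex conjugation. Let $E^+$ be the fixed field.

We say that $T_\iota$ is \emph{ordinary at $w$} if it has a $G_{L_w}$-stable flag whose graded pieces, starting with the subrepresentation, are unramified twists of $\epsilon$, $1$ and $\epsilon^{-1}$.

\begin{cor}\label{cor:gl3}
Let $L$ and $\Pi$ be as in Theorem \ref{thm:main}, and assume hypotheses (1) and (2) of that theorem. Suppose that $E^+$ has only one prime above $p$. If $T_\iota$ is ordinary at $w$, then $r_{p,\iota}(\Pi)|_{G_{L_w}}$ is indecomposable.
\end{cor}

\begin{proof}
The three Frobenius eigenvalues have distinct valuations, so hypothesis (3) holds. Moreover the middle graded piece has Frobenius eigenvalue $1$, and is therefore the trivial character.

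Up to the action of $\Gal(\Qpbar/\Q_p)$ on coefficients, $T_\iota$ depends only on the prime of $E$ induced by $\iota^{-1}$. Composing $\iota$ with complex conjugation replaces $T_\iota$ by its dual. By Lemma \ref{lem:split}(1), the vanishing of $H^0(G_{L_w},T_\iota)$ thus depends only on the induced prime of $E^+$. There is only one such prime, so Theorem \ref{thm:main} shows that, for our given $\iota$, neither $T_\iota$ nor its dual has a non-zero $G_{L_w}$-invariant vector.

It follows that the two-dimensional subrepresentation and the two-dimensional quotient determined by the flag are both non-split. The three graded pieces are distinct. A non-trivial direct sum decomposition would separate two adjacent ones, and so would split one of these two extensions.
\end{proof}

Finally we turn to Hilbert modular forms. Let $\pi$ be the cuspidal representation of $\GL_2(\A_F)$ generated by a newform of parallel weight two, and let $\rho_\iota:G_F\to\GL_2(\Qpbar)$ be its Galois representations. At an unramified place $u$, write $\alpha_u,\beta_u$ for the Satake parameters. Let $E_\pi$ be the field generated by the numbers
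\[
\alpha_u/\beta_u+1+\beta_u/\alpha_u .
\]
This is a subfield of the coefficient field of the newform.

\begin{thm}\label{thm:hilbert}
Let $F$ be any totally real field, and let $\pi$ be a non-CM cuspidal representation of $\GL_2(\A_F)$ of parallel weight two. Let $p$ be an odd prime which is unramified in $F$ and above which $\pi$ is unramified, and let $v|p$.
\begin{enumerate}
\item Suppose that $\alpha_v/\beta_v$ is not a root of unity. (This holds if some $\rho_\iota$ is ordinary at $v$.) Then there is an $\iota$ such that $\rho_\iota$ is indecomposable on every open subgroup of $G_{F_v}$.
\item If in addition $E_\pi$ has only one prime above $p$, then this conclusion holds for every $\iota$.
\end{enumerate}
\end{thm}

\begin{proof}
In the ordinary case $\iota^{-1}(\alpha_v/\beta_v)$ is not a unit, which justifies the parenthetical remark.

Choose a totally negative $b\in F^\times$ which is a unit above $p$ and is not a square modulo $v$, and put $L=F(\sqrt b)$. Then $p$ is unramified in $L$ and $v$ is inert; let $w$ be the place above it. Since $\pi$ is regular and non-CM, it is not dihedral. Its adjoint lift $\Ad\pi$ to $\GL_3(\A_F)$ is therefore cuspidal \cite{GJ}, and so is the base change $\Pi$ of $\Ad\pi$ to $L$ \cite{AC}. The representation $\Pi$ is RACSDC of weight $0$, it is unramified above $p$, and
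\[
T_\iota\cong(\ad^0\rho_\iota)|_{G_L}.
\]

Each $\rho_\iota$ is irreducible, is not induced, and has distinct Hodge--Tate weights. The Zariski closure of its image therefore contains $\SL_2$, and so $\Pi$ is non-CM. The Satake parameters of $\Pi_w$ are $1$ and $(\alpha_v/\beta_v)^{\pm2}$.

By Theorem \ref{thm:main}, there is an $\iota$ for which no open subgroup of $G_{F_v}$ fixes a non-zero vector of $\ad^0\rho_\iota$. If $\rho_\iota$ were a sum of two characters on such a subgroup, then the endomorphism $\mathrm{diag}(1,-1)$ would be a fixed vector. This proves (1).

Up to the action of $\Gal(\Qpbar/\Q_p)$ on coefficients, $\ad^0\rho_\iota$ depends only on the prime of $E_\pi$ induced by $\iota^{-1}$. This gives (2).
\end{proof}

\begin{cor}
Let $f$ be a Hilbert newform of parallel weight two with rational Hecke eigenvalues, over any totally real field $F$. Let $p$ be an odd prime which is prime to the level and to the discriminant of $F$, and let $v|p$ be a place at which $f$ is ordinary. If the $p$-adic representation of $f$ splits on $G_{F_v}$, then $f$ has complex multiplication.
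\end{cor}

\begin{proof}
Here $E_\pi=\Q$, so this follows from part (2) of Theorem \ref{thm:hilbert}.
\end{proof}

\begin{rem}
Some hypothesis on $\alpha_v/\beta_v$ is necessary in Theorem \ref{thm:hilbert}. If a non-CM elliptic curve over $\Q$ has good reduction at $p$ with $a_p=0$, then its $p$-adic representation, with coefficients in $\Qpbar$, is a sum of two characters over the unramified quadratic extension of $\Q_p$.
\end{rem}

\end{document}
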